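# Curves on very general abelian varieties have superpolynomial genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for large $g$, every curve on a very general abelian variety of dimension $g$ has geometric genus greater than $g^{(\log g)/10}$. The best previous lower bound, due to Pirola in 1995, was quadratic in $g$. Our bound holds in every characteristic, and also for very general complex abelian varieties with real multiplication. It follows from a theorem on tropical curves, which we show to be optimal up to the constant in the exponent.

## 1. Introduction

Every abelian variety is a quotient of a Jacobian. How large must that Jacobian be? Let $\gamma(g)$ be the least geometric genus of a curve on a very general complex principally polarized abelian variety $A$ of dimension $g$. Since $A$ is simple, this is also the least dimension of a Jacobian that surjects onto $A$.

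### Previous results

For $g\ge4$ the known bounds are
$$\frac{g(g-1)}2+1\ \le\ \gamma(g)\ \le\ 1+\frac{g-1}{2}\,g!.$$
The lower bound is due to Pirola [Pi]; see also Bardelli–Ciliberto–Verra [BCV]. The upper bound comes from intersecting translates of the theta divisor.

Tsimerman [Ts, Question 1.1] asks for the value of this invariant over an algebraically closed field, and calls the gap between the bounds "a huge chasm". He proves that, for $g\geq4$, some $g$-dimensional abelian variety over $\overline{\mathbb Q}$ is not a quotient of any Jacobian of dimension at most $2g-1$.

There has been progress on neighbouring invariants. The gonality of curves on $A$ tends to infinity with $g$ (Voisin [Vo]), at least linearly (Martin [Ma]). Their degree grows at least exponentially (Engel–Schreieder [ES], building on [EGFS]). A lower bound for the degree does not bound the genus, since multiplication maps raise the degree without raising the genus. To my knowledge it was not known that $\gamma(g)/g^2$ is unbounded.

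### New results

Logarithms are natural, and $g_0$ denotes a sufficiently large absolute constant.

**Theorem A.** *Let $g\ge g_0$. Let $A$ be a very general principally polarized abelian variety of dimension $g$ over an uncountable algebraically closed field of any characteristic. Then every curve on $A$ has geometric genus greater than*
$$g^{(\log g)/10}.$$
*In particular, $\gamma(g)$ grows faster than every polynomial in $g$.*

The least genus of a curve is an isogeny invariant, so over $\mathbb C$ the theorem holds for every polarization type. The same bound holds in families with only $g$ moduli.

**Theorem B.** *Let $F$ be any totally real field of degree $g\ge g_0$. The conclusion of Theorem A holds for a very general complex principally polarized abelian variety of dimension $g$ with real multiplication by $\mathcal O_F$.*

**Corollary C.** *Let $k\ne\overline{\mathbb Q}$ be an algebraically closed field of characteristic $0$, possibly countable. For $g\ge g_0$, some $g$-dimensional abelian variety over $k$ receives no nonzero homomorphism from a Jacobian of dimension at most $g^{(\log g)/10}$.*

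These results come from a theorem about graphs. Let $Q$ be a positive definite symmetric real $g\times g$ matrix, and put $T_Q=\mathbb R^g/Q\mathbb Z^g$. A *tropical curve* in $T_Q$ is a finite metric graph $\Gamma$ with at least one edge, together with a continuous map $\varphi:\Gamma\to T_Q$, such that:

* on each edge $e=[0,\ell_e]$, the map is affine with velocity $x_e\in\mathbb Q^g\setminus\{0\}$;
* at each vertex, the outgoing velocities sum to zero (*balancing*).

For $p\in\mathbb R^g$, let $\operatorname{rk}p$ be the dimension of the $\mathbb Q$-span of the coordinates of $p$. Put
$$D(Q)=\min\{\operatorname{rk}\lambda:\ 0\ne\lambda\in Q\mathbb Z^g\}.$$
If the $Q_{ij}$ with $i\le j$ are linearly independent over $\mathbb Q$, then $D(Q)=g$. Indeed, for rational $u,y$ the relation $u^TQy=0$ then forces $uy^T+yu^T=0$, so $u=0$ or $y=0$.

**Theorem D.**

1. *If $D=D(Q)\ge g_0$, every tropical curve in $T_Q$ has more than $3D^{(\log D)/10}$ edges.*
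2. *For $g\ge2$, every $T_Q$ contains a tropical curve with at most $g^{C\log g}$ edges, where $C$ is an absolute constant.*

Thus for very general $Q$ the smallest tropical curve has size $\exp(\Theta((\log g)^2))$. The curves in part 2 are not claimed to lift to algebraic curves. We do not determine the true order of $\gamma(g)$, and we do not improve Tsimerman's bound over $\overline{\mathbb Q}$ itself.

### Method

We regard $\mathbb R$ as a vector space over $\mathbb Q$ and consider exterior products of affine functions on a tropical curve. A reciprocity law shows that no nonzero constant is a sum of such objects with small supports (§2). On the other hand, a Hilbert series estimate gives cutoff functions separating sets of edges that are far apart in the metric $\operatorname{rk}(p-p')$ (§3). If there are few edges, these cutoffs combine, over about $\log D$ scales, into a forbidden partition of unity (§4).

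The reciprocity law is a tropical analogue of reciprocity for tame symbols in Milnor $K$-theory. Multilinear invariants of tropical cycles with generic periods appear in Kontsevich's approach to the Hodge conjecture, described in [Zh]. Degeneration to graphs is central to [EGFS]. The use of ball growth in §4 is inspired by Gromov's systolic arguments [Gr].

## 2. Sections and reciprocity

In §§2–4 we fix a tropical curve $\varphi:\Gamma\to T_Q$ with $n$ edges, and assume $D=D(Q)\ge2$. Then $\Gamma$ has no loops, because $\operatorname{rk}(\ell_ex_e)=1$. The *origin* of an edge $e=[0,\ell_e]$ is its endpoint $0$. A *lift* of a vertex, edge or subgraph means a continuous lift to $\mathbb R^g$ of the restriction of $\varphi$. A lift of a vertex determines a lift of each adjacent edge.

Let $Y\subset\mathbb R$ be the $\mathbb Q$-span of the entries of $Q$, the lengths $\ell_e$, and the coordinates of all lifts of vertices. It has finite dimension $N$. Define $\mathbb Q$-vector spaces of affine functions on $\mathbb R^g$ and on $e$:
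$$E=\{p\mapsto\langle u,p\rangle+y:\ u\in\mathbb Q^g,\ y\in Y\},\qquad E_e=\{s\mapsto as+y:\ a\in\mathbb Q,\ y\in Y\}.$$
All exterior algebras are taken over $\mathbb Q$. The algebra of *constants*
$$R=\textstyle\bigwedge Y$$
is a subalgebra of $\bigwedge E$ and of each $\bigwedge E_e$. A lift of $e$ gives a restriction homomorphism $\bigwedge E\to\bigwedge E_e$, written $F\mapsto F|_e$. It is the identity on $R$.

**Definition.** A *section* is a family $f=(f_e)$, with $f_e\in\bigwedge E_e$, satisfying the following condition. For each lifted vertex $v$ there is $F_v\in\bigwedge E$ such that $F_v|_e=f_e$ for all edges $e$ at $v$.

Translation by $Q\mathbb Z^g$ preserves $E$, so it suffices to check one lift of each vertex. Sections form an algebra containing $R$.

The *support* of $f$ is the set of edges with $f_e\ne0$. Call $f$ *small* if the closed subgraph formed by its support admits a lift. Let $\mathcal N$ be the ideal of finite sums of small sections.

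**Proposition 2.1.** $R\cap\mathcal N=0$.

*Proof.* Let $v$ be an endpoint of $e$, and let $s_v\in E_e$ be the distance from $v$. Every element of $\bigwedge E_e$ is uniquely of the form $a+s_v\wedge b$ with $a,b\in R$. Define its residue by
$$\partial_{v,e}(a+s_v\wedge b)=b.$$
If $w$ is the other endpoint, then $s_w=\ell_e-s_v$, so $\partial_{w,e}=-\partial_{v,e}$. For $u_1,\dots,u_k\in E_e$ with outgoing slopes $u_i'\in\mathbb Q$ at $v$,
$$\partial_{v,e}(u_1\wedge\dots\wedge u_k)=\sum_i(-1)^{i-1}u_i'\;u_1(v)\wedge\dots\wedge\widehat{u_i(v)}\wedge\dots\wedge u_k(v).$$
If the $u_i$ come from $E$, their values at $v$ do not depend on $e$, and their outgoing slopes sum to zero by balancing. Hence
$$\sum_{e\ni v}\partial_{v,e}(F|_e)=0\qquad\text{for all }F\in\textstyle\bigwedge E.\tag{1}$$

Let $\vartheta(p)=\frac12\langle p,Q^{-1}p\rangle$. For $y\in\mathbb Z^g$, the function
$$\vartheta(p+Qy)-\vartheta(p)=\langle y,p\rangle+\tfrac12\langle y,Qy\rangle\tag{2}$$
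belongs to $E$. Choose a lift of each vertex $v$. For an edge $e$ at $v$, let $\vartheta_{v,e}$ be the pullback of $\vartheta$ along the resulting lift of $e$. If $e$ runs from $v$ to $w$, then (2) shows that
$$\theta_e:=\vartheta_{v,e}-\vartheta_{w,e}\in E_e .$$
For a section $f$, define
$$\Phi(f)=\sum_{e:\,v\to w}\partial_{v,e}(\theta_e\wedge f_e)\in R .$$
Each edge occurs once in this sum, and its term does not depend on its orientation.

Changing the lift of one vertex $v$ adds to all the $\vartheta_{v,e}$ the restrictions of a single function $G\in E$. This changes $\Phi(f)$ by $\sum_{e\ni v}\partial_{v,e}((G\wedge F_v)|_e)$, which is zero by (1). So $\Phi$ is independent of the lifts. If $f$ is small, we can choose the lifts so that $\theta_e=0$ on its support. Therefore $\Phi(\mathcal N)=0$.

For $\beta\in R$ we have $\Phi(\beta)=\kappa\beta$, where $\kappa=\sum_e\theta_e'\in\mathbb Q$. Evaluating the slope at $s=\ell_e$ gives
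$$\theta_e'=\ell_e\langle x_e,Q^{-1}x_e\rangle+\vartheta_{v,e}'(0)-\vartheta_{w,e}'(\ell_e).$$
The terms $\vartheta_{v,e}'(0)$ and $-\vartheta_{w,e}'(\ell_e)$ are the outgoing derivatives of $\vartheta$ at the lifted vertices. By balancing, they cancel in the sum over all edges. Thus
$$\kappa=\sum_e\ell_e\langle x_e,Q^{-1}x_e\rangle>0,$$
and $\Phi$ is injective on $R$. ∎

## 3. Large ideals and cutoffs

Since $R$ is far from being a domain, we need a criterion for a product of many ideals to be nonzero. For a homogeneous ideal $J\subset R$ and $0<\tau<1$, put
$$\varepsilon_\tau(J)=\sum_{k=0}^N\dim(R/J)_k\;\tau^k(1-\tau)^{N-k}.$$
Codimension is subadditive, so
$$\varepsilon_\tau(J\cap J')\le\varepsilon_\tau(J)+\varepsilon_\tau(J').\tag{3}$$

**Lemma 3.1.** *Let $J_1,\dots,J_M$ be homogeneous ideals of $R$, not necessarily distinct, and let $\tau_i\in(0,1)$. If $\sum_i\tau_i\le1$ and $\sum_i\varepsilon_{\tau_i}(J_i)<1$, then $J_1\cdots J_M\ne0$.*

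*Proof.* Fix a basis $y_1,\dots,y_N$ of $Y$. Order the monomials $y_S$, for $S\subset\{1,\dots,N\}$, by the weight $\sum_{j\in S}2^j$. By Gaussian elimination, exactly $\dim(J_i)_k$ monomials occur as leading monomials of nonzero elements of $(J_i)_k$.

Choose disjoint random sets $S_1,\dots,S_M$ as follows. Independently, each index goes into $S_i$ with probability $\tau_i$, and into none of the sets with probability $1-\sum\tau_i$. The probability that $y_{S_i}$ is not the leading monomial of a homogeneous element of $J_i$ is exactly $\varepsilon_{\tau_i}(J_i)$.

By the union bound, there are disjoint sets $S_i$ and elements $\beta_i\in J_i$ with leading monomials $y_{S_i}$. Weights add under nonzero products of monomials. Hence $\beta_1\wedge\dots\wedge\beta_M$ has leading monomial $y_{S_1\cup\dots\cup S_M}$, and is nonzero. ∎

**Lemma 3.2.** *Let $a,b\in Y^g$. Let $\mathsf A$ and $\mathsf B$ be sets of at most $n$ lifted edges each. Suppose that the origin $p$ of each edge in $\mathsf A$ satisfies $\operatorname{rk}(p-a)\le r$, and likewise for $\mathsf B$ and $b$. Let $J$ be the set of $\beta\in R$ for which some $F\in\bigwedge E$ satisfies*
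$$F|_e=\beta\quad(e\in\mathsf A),\qquad F|_e=0\quad(e\in\mathsf B).$$
*Then $J$ is a homogeneous ideal, and*
$$\varepsilon_\tau(J)\le n^2(1-\tau)^{\operatorname{rk}(a-b)-2r-2}.$$

*Proof.* Let $I_{\mathsf A}$ be the kernel of $\bigwedge E\to\prod_{e\in\mathsf A}\bigwedge E_e$, and define $I_{\mathsf B}$ similarly. Then $J=R\cap(I_{\mathsf A}+I_{\mathsf B})$, which is a homogeneous ideal.

Let $Y_0$ be the span of the coordinates of $a-b$. Put $d=\dim Y_0$ and write $Y=Y_0\oplus Y_1$. Choose a subspace $U\subset\mathbb Q^g$ that maps isomorphically onto $Y_0$ under $u\mapsto\langle u,a-b\rangle$. Put
$$U_a=\{\langle u,\,\cdot-a\rangle:u\in U\},\qquad U_b=\{\langle u,\,\cdot-b\rangle:u\in U\}.$$
The subspace $E'=U_a+U_b+Y_1$ of $E$ contains $Y_0$. It therefore equals $U\oplus Y$, of dimension $d+N$, and the sum defining $E'$ is direct. So
$$R\subset\textstyle\bigwedge E'=\bigwedge U_a\otimes\bigwedge U_b\otimes\bigwedge Y_1 .$$
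It follows that $R/J$ is a graded subquotient of
$$\frac{\bigwedge U_a}{I_{\mathsf A}\cap\bigwedge U_a}\otimes\frac{\bigwedge U_b}{I_{\mathsf B}\cap\bigwedge U_b}\otimes\textstyle\bigwedge Y_1.\tag{4}$$

On an edge $e\in\mathsf A$ with origin $p$, the function $\langle u,\cdot-a\rangle$ restricts to $\langle u,p-a\rangle+s\langle u,x_e\rangle$. Hence $\dim(U_a|_e)\le r+1$. The first factor of (4) embeds in $\bigoplus_{e\in\mathsf A}\bigwedge(U_a|_e)$, so its Hilbert series at $t>0$ is at most $n(1+t)^{r+1}$. The same holds for the second factor. Therefore
$$\sum_k\dim(R/J)_k\,t^k\le n^2(1+t)^{2r+2+N-d}.$$
Take $t=\tau/(1-\tau)$ and multiply by $(1-\tau)^N$. ∎

## 4. Proof of Theorem D(1)

For edges $e,e'$ of $\Gamma$, let $d(e,e')$ be the minimum of $\operatorname{rk}(p-p')$ over all lifts $p,p'$ of their origins. Since rank is subadditive, $d$ is an integer-valued pseudometric. Edges sharing a vertex are at distance at most $2$. Write $B(c,r)=\{e:d(e,c)\le r\}$.

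Fix a lift $\tilde c$ of the origin of each edge $c$. Suppose $1\le\rho<D/4$. Each $e\in B(c,\rho)$ then has a unique lift whose origin $p$ satisfies $\operatorname{rk}(p-\tilde c)\le\rho$. We call it the *$c$-lift* of $e$. These lifts have two properties.

* **They realize distances.** The difference of two of their origins has rank at most $2\rho$. Adding a nonzero lattice vector gives rank at least $D-2\rho>2\rho$.
* **They agree at common vertices.** Two resulting lifts of one vertex differ by a lattice vector of rank at most $2\rho+2<D$, which must be zero.

In particular, any section supported in $B(c,\rho)$ is small.

For a set $Z$ of edges, let $\mathcal S(Z,r)$ be the space of sections supported in $\bigcup_{c\in Z}B(c,r)$.

**Proposition 4.1.** *Let $r\ge3$ and $K\ge1$ be integers with $24r<D$, and let $Z$ be a set of edges. There are a subset $Z'\subset Z$ and a homogeneous ideal $\mathfrak a\subset R$ such that*
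$$|Z'|\le|Z|/K,\qquad \varepsilon_\tau(\mathfrak a)\le n^4(1-\tau)^{r-3}\quad(0<\tau<1),$$
*and*
$$\mathfrak a^{K^2}\,\mathcal S(Z,r)\subset\mathcal S(Z',11r)+\mathcal N .$$

*Proof.* **The ideal.** Consider the ordered pairs $c,c'\in Z$ with
$$3r-1\le d(c,c')\le5r.\tag{5}$$
Both $B(c,r)$ and $B(c',r)$ lie in $B(c,6r)$. Apply Lemma 3.2 to their $c$-lifts, taking for $a,b$ the origins of the $c$-lifts of $c,c'$. This gives an ideal $J_{c,c'}$ with $\varepsilon_\tau(J_{c,c'})\le n^2(1-\tau)^{r-3}$. Let $\mathfrak a$ be the intersection of these ideals, or $R$ if there are none. There are at most $n^2$ pairs, so (3) gives the required estimate.

Call $c\in Z$ *sparse* if $|Z\cap B(c,5r)|\le K$, and *dense* otherwise.

**Cutting near one sparse centre.** Let $c$ be sparse and let $f\in\mathcal S(Z,r)$. Let $\beta=\beta_1\wedge\dots\wedge\beta_K$ with all $\beta_i\in\mathfrak a$. We claim that there is a section $\chi_c$ with
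$$\operatorname{supp}\chi_c\subset\operatorname{supp}f\cap B(c,4r),\qquad \chi_c=\beta\wedge f\ \text{ on }B(c,r).\tag{6}$$

Let $c_1,\dots,c_k$ be the elements $c'\in Z$ satisfying (5). Since $c$ is sparse, $k\le K$. Using $c$-lifts throughout, choose $F_i\in\bigwedge E$ restricting to $\beta_i$ on $B(c,r)$ and to $0$ on $B(c_i,r)$. Then
$$F=F_1\wedge\dots\wedge F_k\wedge\beta_{k+1}\wedge\dots\wedge\beta_K$$
restricts to $\beta$ on $B(c,r)$ and to $0$ on every $B(c_i,r)$. Define
$$(\chi_c)_e=\begin{cases}F|_e\wedge f_e,&e\in B(c,4r),\\0,&\text{otherwise.}\end{cases}$$

Suppose $4r-1\le d(e,c)\le4r$ and $f_e\ne0$. Then $e\in B(c',r)$ for some $c'\in Z$, and the triangle inequality gives (5). So $F|_e=0$. Thus $\chi_c$ vanishes on every edge with $d(e,c)\ge4r-1$.

Now consider a vertex $v$. If all edges at $v$ lie in $B(c,4r)$, their $c$-lifts agree at $v$, and $F\wedge F_v$ represents $\chi_c$ there. Otherwise some edge at $v$ has distance at least $4r+1$ from $c$. All edges at $v$ then have distance at least $4r-1$, and $0$ represents $\chi_c$ there. Hence $\chi_c$ is a section. It satisfies (6), and so it is small.

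**Removing all sparse centres.** Colour the sparse centres greedily with $K$ colours, so that distinct centres of the same colour are more than $5r$ apart. For such centres $c,c'$, the balls $B(c,4r)$ and $B(c',r)$ are disjoint. Summing over the centres of one colour, form
$$f'=\beta\wedge f-\sum_c\chi_c .$$
By (6), this section is supported in $\operatorname{supp}f$ and vanishes on $B(c,r)$ for every $c$ of that colour. It is congruent to $\beta\wedge f$ modulo $\mathcal N$.

Repeat this for each colour in turn, each time using $K$ further arbitrary elements of $\mathfrak a$. We obtain
$$\mathfrak a^{K^2}\mathcal S(Z,r)\subset\mathcal S(Z_{\rm dense},r)+\mathcal N.$$

**The dense centres.** Let $Z'$ be a maximal subset of $Z_{\rm dense}$ whose elements are more than $10r$ apart. By maximality, $\mathcal S(Z_{\rm dense},r)\subset\mathcal S(Z',11r)$. The balls $B(c,5r)$ with $c\in Z'$ are disjoint, and each contains more than $K$ elements of $Z$. So $|Z'|\le|Z|/K$. ∎

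*Proof of Theorem D(1).* Put $L=\log D$. Suppose that $D$ is large and $n\le3e^{L^2/10}$. Set
$$r_j=11^j\lceil L^3\rceil,\qquad K_j=\lfloor11^{j/2}\rfloor,\qquad\tau_j=L^2/r_j .$$
Let $m$ be the number of integers $j\ge0$ with $24r_j<D$. Then $m=(1+o(1))L/\log11$ as $D\to\infty$, so
$$\log\prod_{j<m}K_j=(1+o(1))\frac{L^2}{4\log11}.$$
Since $4\log11<9.6$, we have $\prod_{j<m}K_j>n$ for large $D$.

Let $Z_0$ be the set of all edges, so that $1\in\mathcal S(Z_0,r_0)$. For $j=0,\dots,m-1$, apply Proposition 4.1 to $(r_j,K_j,Z_j)$, obtaining $\mathfrak a_j$ and $Z_{j+1}$. Then $|Z_m|\le n/\prod K_j<1$, so $Z_m$ is empty. By Proposition 2.1,
$$\prod_{j<m}\mathfrak a_j^{K_j^2}\subset R\cap\mathcal N=0.\tag{7}$$

We now apply Lemma 3.1 to the list in which $\mathfrak a_j$ occurs $K_j^2$ times. First,
$$\sum_{j<m}K_j^2\tau_j\le m/L\le1.$$
Second, for large $D$,
$$\varepsilon_{\tau_j}(\mathfrak a_j)\le81\,e^{2L^2/5}\,e^{-L^2+3\tau_j}\le e^{-L^2/2}.$$
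Since $\sum_{j<m}K_j^2\le D$, this gives
$$\sum_{j<m}K_j^2\,\varepsilon_{\tau_j}(\mathfrak a_j)\le e^{L-L^2/2}<1 .$$
So the product in (7) is nonzero, a contradiction. All the largeness conditions involve $D$ alone. ∎

## 5. Proofs of Theorems A and B

Let $\mathbb K$ be an algebraically closed field, complete for a nontrivial real valuation $\operatorname{val}$. We use two standard facts about Berkovich spaces over $\mathbb K$.

**Uniformization** ([BL], [FC]). Let $q=(q_{ij})$ be a symmetric matrix with entries in $\mathbb K^\times$ such that $Q=(\operatorname{val}q_{ij})$ is positive definite. The quotient of $(\mathbb G_m^g)^{\rm an}$ by the group generated by the columns of $q$ is the analytification of a principally polarized abelian variety $A_q$. Coordinatewise valuation induces a continuous map $\operatorname{trop}:A_q^{\rm an}\to T_Q$. The covering $(\mathbb G_m^g)^{\rm an}\to A_q^{\rm an}$ is the pullback of $\mathbb R^g\to T_Q$.

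**Skeleta and the slope formula** ([BPR], [Th]). Let $C$ be a smooth connected projective curve of genus $h$. Then $C^{\rm an}$ retracts onto a finite connected metric graph $\Sigma$ with $b_1(\Sigma)\le h$. The complement of $\Sigma$ is a disjoint union of open discs, and the open edges of $\Sigma$ are skeleta of open annuli. The valuation of an invertible analytic function is constant on an open disc, and is affine with integer slope on the skeleton of an open annulus. If the function is defined near a vertex, its outgoing slopes there sum to zero.

**Proposition 5.1.** *If a smooth connected projective curve $C$ of genus $h$ has a nonconstant map $f:C\to A_q$, then $T_Q$ contains a tropical curve with at most $3h$ edges.*

*Proof.* The map $f$ lifts to $(\mathbb G_m^g)^{\rm an}$ on each open disc and annulus, since these are simply connected. It also lifts near each vertex. Apply the slope formula to the coordinates of these lifts. We find that $\operatorname{trop}\circ f$ factors through $\Sigma$, has integer velocity on each edge, and is balanced.

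This map is not constant. Otherwise $f$ would lift globally to $(\mathbb G_m^g)^{\rm an}$. The coordinates of the lift would be analytic functions on a projective curve, hence constant.

Delete the edges of velocity zero and keep a component containing an edge. By balancing, it has no vertex of valence one, and the two edges at a vertex of valence two can be merged. We arrive at a single loop or at a graph with all valences at least three. In either case the number of edges is at most three times the first Betti number, hence at most $3h$. ∎

We also need the usual specialization principle.

**Lemma 5.2.** *Let $\mathcal A\to S$ be a polarized abelian scheme over an integral variety. Suppose a geometric fibre over the generic point receives a nonconstant map from a smooth projective curve of genus $h$. Then every geometric fibre receives such a map from a curve of genus at most $h$.*

*Proof.* By spreading out and specializing, the existence of such a map is unaffected by extension of the algebraically closed ground field. Given a nongeneric point $s\in S$, choose a discrete valuation ring whose spectrum maps to $S$, with generic point over the generic point and closed point over $s$. After a finite extension, the map is defined over its fraction field and the curve has a regular semistable model. The map extends to this model, because abelian varieties contain no rational curves. The pullback of a relatively ample line bundle has positive degree on the special fibre. Thus some component is not contracted, and its normalization has genus at most $h$. ∎

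*Proof of Theorem A.* Let $k_0$ be the algebraic closure of the prime field. Let $S/k_0$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level structure, the level being at least $3$ and invertible in $k_0$. It is irreducible [FC]. Since $k_0$ is countable, a very general abelian variety lies over the generic point of $S$.

Let $\mathbb K=k_0((t^{\mathbb R}))$ be the Hahn series field, which is complete and algebraically closed. Choose a positive definite $Q$ whose entries $Q_{ij}$, $i\le j$, are linearly independent over $\mathbb Q$. Put $q_{ij}=t^{Q_{ij}}$. Then $D(Q)=g$. By Proposition 5.1 and Theorem D(1), every curve mapping nontrivially to $A_q$ has genus greater than $g^{(\log g)/10}$. Since $A_q$ is a geometric fibre of the universal family over $S$, Lemma 5.2 finishes the proof. ∎

*Proof of Theorem B.* Take $k_0=\overline{\mathbb Q}$ and $\mathbb K$ as above. Let $w_1,\dots,w_g$ be a $\mathbb Z$-basis of $\mathcal O_F$. Choose an injective $\mathbb Q$-linear map $\psi:F\to\mathbb R$ so close to the trace that $Q_{ij}=\psi(w_iw_j)$ is positive definite. A nonzero vector of $Q\mathbb Z^g$ has coordinates $\psi(w_iy)$ for some $0\ne y\in\mathcal O_F$. These span $\psi(F)$, so $D(Q)=g$.

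Put $q_{ij}=t^{Q_{ij}}$. Then $A_q$ is the quotient of $\operatorname{Hom}(\mathcal O_F,\mathbb G_m)$ by the group of points $x\mapsto t^{\psi(xy)}$, for $y\in\mathcal O_F$. So $\mathcal O_F$ acts on $A_q$, symmetrically for the principal polarization. In characteristic $0$, the moduli space of principally polarized abelian varieties with such an action is irreducible: its complex points form a quotient of a product of upper half-planes. Add level structure, take the component containing $A_q$, and conclude as before. ∎

## 6. Countable fields

We prove Corollary C by choosing an algebraic arc with a sufficiently general jet. The idea of prescribing a high-order local condition on a curve in moduli is taken from Shankar–Tsimerman [ST].

*Proof of Corollary C.* The field $k$ contains a copy of $\overline{\mathbb Q(t)}$. It therefore suffices to find an abelian variety over $\overline{\mathbb Q(t)}$ that receives no nonzero homomorphism from a Jacobian of dimension less than $\gamma(g)$.

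Let $\mathfrak H_g$ be the Siegel upper half-space, of real dimension $d=g(g+1)$. For $h<\gamma(g)$, let $\mathcal T_h$ be the set of Jacobian period matrices in the Siegel fundamental domain of $\mathfrak H_h$. It is definable in the o-minimal structure $\mathbb R_{\rm an,exp}$ [PS].

For a real $2g\times2h$ matrix $M$, let $Z_M$ be the set of $z\in\mathfrak H_g$ such that, for some $z'\in\mathcal T_h$, the matrix $M$ is complex linear for the complex structures defined by $z'$ and $z$. The sets $Z_M$ form a definable family. If $M$ is integral and nonzero, then $Z_M$ has empty interior, by the definition of $\gamma(g)$. We must avoid these countably many sets.

Restrict to the definable subfamily of all $Z_M$ with empty interior, and take $s=4g\gamma(g)$. By $C^s$ cell decomposition [vdD], each member is a finite union of $C^s$ cells of dimension less than $d$, varying definably with $M$. The $s$-jets of real arcs lying in these cells, for all $M$ and $h$, form a definable set of dimension at most
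$$4g\gamma(g)+(s+1)(d-1)<(s+1)d.$$
This set therefore misses a nonempty open subset $\Omega$ of the space of all $s$-jets.

Choose étale coordinates, defined over $\overline{\mathbb Q}$, on a dense open subset of a fine moduli space. Consider arcs given in these coordinates by polynomials with algebraic coefficients. The jets of their lifts to $\mathfrak H_g$ are dense. So there is such a lift $a:[-\epsilon,\epsilon]\to\mathfrak H_g$ all of whose $s$-jets lie in $\Omega$.

For each nonzero integral $M$, the definable set $a^{-1}(Z_M)$ contains no interval, so it is finite. Choose a transcendental $t\in[-\epsilon,\epsilon]$ outside all these sets. The abelian variety with period matrix $a(t)$ is defined over $\overline{\mathbb Q(t)}$ and has the required property. ∎

## 7. Proof of Theorem D(2)

This section is not used in the preceding proofs. Call a quantity *moderate* if it is at most $\exp(O((\log g)^2))$, with an absolute constant. Measures are finitely supported, with rational masses. We write $\mathbf e_i$ for the coordinate vectors and $\mathbf 1=(1,\dots,1)$.

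### A transport problem

An *elementary relation* in $\mathbb R^m$ is a signed measure
$$\rho=\delta_p-(1-a)\delta_{p'}-a\delta_{p''},\qquad p=(1-a)p'+ap'',\tag{8}$$
where $a\in\mathbb Q\cap(0,1)$ and $p''-p'=\ell\mathbf e_i$ for some $i$ and some $\ell>0$. A *move* replaces a nonnegative measure $\mu$ by a nonnegative measure $\mu+c\rho$. Moves are reversible.

To *spread* $\delta_0$ over a finite set $T$, assign an equal share of its mass to each $t\in T$. For $i=1,\dots,m$ with $t_i\ne0$, take half of the part of that share which has reached $(t_1,\dots,t_{i-1},0,\dots,0)$. Send it in equal parts to $(t_1,\dots,t_{i-1},\pm t_i,0,\dots,0)$. This takes at most $m|T|$ moves and produces a probability measure $\nu_T$. Every point of $T$ is visited, and every point, once visited, keeps mass at least $4^{-m}/|T|$.

**Lemma 7.1.** *Let $m=g-1$ and $\sigma=\sum_{i=1}^m(\delta_{\mathbf e_i}-\delta_0)$. For some rational $\eta>0$ there is a sequence of nonnegative measures on $\mathbb Q^m$, of moderate length and with supports of moderate size, such that:*

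* *every measure has positive mass at $0$;*
* *one step adds $\eta\sigma$, and every other step is a move;*
* *the last measure is the translate of the first by $\eta\mathbf 1$.*

*Proof.* Write $[x]$ for a linear combination of elementary relations with coefficients $O(x)$. The implied constants may depend on $g$, but not on $\eta$. Put $p_i=\eta(\mathbf e_1+\dots+\mathbf e_i)$ and
$$\rho_i=\delta_{p_i}-(1-\eta)\delta_{p_{i-1}}-\eta\,\delta_{p_{i-1}+\mathbf e_i}.$$
For $k\le m$, let $\alpha_k(a)$ be the polynomial of degree at most $k$, with values in signed measures on $\mathbb Q^k$, such that $\alpha_k(b)=\delta_{b\mathbf 1}$ for $b=0,\dots,k$. We claim that, for rational $a\in[0,m+1]$,
$$\begin{aligned}
\delta_{a\mathbf 1}-\alpha_k(a)&=[1],\\
\delta_{\eta\mathbf 1}-\alpha_k(\eta)&=\rho_1+\dots+\rho_k+[\eta],\\
\alpha_k'(0)&=\textstyle\sum_{i\le k}(\delta_{\mathbf e_i}-\delta_0)+[1].
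\end{aligned}\tag{9}$$
This is immediate for $k=1$. For $k>1$, write $k=k'+k''$ with $k'=\lfloor k/2\rfloor$, and set $\pi(a)=\alpha_{k'}(a)\otimes\alpha_{k''}(a)$. Then
$$\delta_{a\mathbf 1}-\pi(a)=\delta_{a\mathbf 1}\otimes\big(\delta_{a\mathbf 1}-\alpha_{k''}(a)\big)+\big(\delta_{a\mathbf 1}-\alpha_{k'}(a)\big)\otimes\alpha_{k''}(a).$$
By induction and the product rule, (9) holds with $\pi$ in place of $\alpha_k$. The polynomial $\pi-\alpha_k$ has degree at most $k$, vanishes at $0$, and is $[1]$ at $1,\dots,k$. Lagrange interpolation now gives (9). Each of the $\lceil\log_2m\rceil$ levels multiplies the number of relations by $O(m^2)$, so that number is moderate.

Choose $\beta_0,\dots,\beta_m\in\mathbb Q$ such that
$$\sum_b\beta_b\,\frac{f(b+\eta)-f(b)}\eta=f'(0)$$
for all polynomials $f$ of degree at most $m+1$. At $\eta=0$ this becomes a nonsingular Vandermonde system with solution $(1,0,\dots,0)$. So for small $\eta$ the signed measure $\beta=\sum_b\beta_b\delta_{b\mathbf 1}$ exists and equals $\delta_0+O(\eta)$. Let a star denote translation by $\eta\mathbf 1$. Taking $f=\alpha_m$ and using (9),
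$$\beta^*-\beta=\rho_1+\dots+\rho_m+\eta\sigma+[\eta].\tag{10}$$

Let $T=\{-\eta\mathbf 1,\mathbf 1,2\cdot\mathbf 1,\dots,m\mathbf 1\}$ and $\mu=\beta+C_1\eta(\nu_T-\delta_0)$. For a large integer $C_1$ and small $\eta$, we have $\mu\ge0$, $\mu(0)=1+O(\eta)$ and $\mu^*(0)>0$. Also, (10) holds with $\mu$ in place of $\beta$.

From $\mu^*$ subtract successively $\mu(0)(1-\eta)^{m-i}\rho_i$, for $i=m,\dots,1$. These are moves, and the resulting measure $\mu'$ satisfies
$$\mu'-\mu=\eta\sigma+[\eta].\tag{11}$$

Let $T'$ be the set of points occurring in the terms on the right of (11). Starting from $\mu$, spread mass $\frac12$ from $0$ over $T'$. Every point of $T'$ now has mass bounded below independently of $\eta$. For small $\eta$ we can therefore add the terms of (11) one at a time, keeping these masses positive. Undo the spreading to reach $\mu'$. Finally, reverse the earlier moves to reach $\mu^*$. ∎

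### Constructing the curve

A *chain* is a finite rational combination of segments of rational direction in $\mathbb R^g$, up to subdivision. The *boundary* of $[p,q]$ is $x\otimes(\delta_q-\delta_p)$, where $x$ is the primitive integer vector pointing from $p$ to $q$. A nonzero nonnegative chain whose boundary vanishes in $T_Q$ defines a tropical curve: give a segment of weight $w$ the velocity $wx$. We construct such a chain from moderately many segments. Subdividing to combine overlapping segments keeps their number moderate.

For $G\in\mathrm{GL}_g(\mathbb Q)$, a multiple of $G^{-1}$ maps tropical curves in $T_{GQG^T}$ to tropical curves in $T_Q$. We may therefore assume that all $Q_{ij}>0$ and that $Q$ is as close to the identity as we wish. Put $s_{ij}=Q_{ij}/\eta$ for $i\ne j$.

**Step 1: lines.** For each $j$, push the sequence of Lemma 7.1 into $\mathbb R^g$ by the map
$$(t_i)_{i\ne j}\mapsto\sum_{i\ne j}t_is_{ij}\mathbf e_i .$$
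Let $P$ be the union of the supports in all $g$ sequences. Modify each sequence by first spreading a small fixed mass from $0$ over $P$, leaving it there, and undoing this at the end.

Assign increasing *heights* in $(-\frac13,\frac13)$ to the steps of each sequence. Put the special step at height $0$, the initial spreading below $-\frac14$, and its reversal above $\frac14$. Put all other steps between $-\frac14$ and $\frac14$. There is $w_0>0$, independent of $Q$, with the following property.

$(*)$ Every point of $\operatorname{supp}\nu_P$ has mass at least $w_0$ at all heights in $[-\frac14,\frac14]$. The points involved in a move at height $h$ have mass at least $w_0$ at all heights strictly between $0$ and $h$.

Consider the part of the line $p+\mathbb R\mathbf e_j$ where $|x_j|\le Q_{jj}/2$. Weight it by the mass of $p$ at height $x_j$ in the $j$-th sequence, and sum over $p$ and $j$. By the last property in Lemma 7.1, the boundaries at the two ends cancel modulo $Q\mathbf e_j$. It remains to cancel the boundaries at the steps.

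**Step 2: the special steps.** Their total boundary is
$$-\eta\sum_{i\ne j}\mathbf e_j\otimes(\delta_{s_{ij}\mathbf e_i}-\delta_0).$$
For $i<j$ put $z=s_{ij}(\mathbf e_i+\mathbf e_j)$, and add
$$\eta\big([0,z]-[s_{ij}\mathbf e_i,z]-[s_{ij}\mathbf e_j,z]\big).$$
Since $s_{ij}=s_{ji}$, this cancels that boundary.

**Step 3: the moves.** Consider a move $c\rho$ at height $h$ in the $j$-th sequence, with notation as in (8). If $i=j$, it contributes no boundary. Otherwise let $q,q',q''$ be the points $p,p',p''$ with $j$-th coordinate replaced by $h$. Put $z=q+\operatorname{sgn}(c)M\ell\,\mathbf e_j$, where $M$ is a large integer.

Add $[q',z]$ and $[q'',z]$, weighted so that the $j$-th components of their velocities have absolute values $|c|(1-a)$ and $|c|a$. Subtract
$$|c|\,[q,z]+\frac{|c|a(1-a)}M\,[q',q''].\tag{12}$$
The resulting boundary is $c\,\mathbf e_j\otimes(\delta_q-(1-a)\delta_{q'}-a\delta_{q''})$, which cancels the boundary of the move.

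For $Q$ close enough to the identity, depending on $M$, these segments are shorter than the gaps between heights. The subtractions in Step 2 and the first term of (12) then only replace the weight of a line, on a short segment, by its value on the other side of the step. They preserve nonnegativity and $(*)$.

**Step 4: positivity.** It remains to cancel the second term of (12). Work in the plane through $p$ parallel to $\mathbf e_i$ and $\mathbf e_j$, and write $p'=(x',y)$ and $p''=(x'',y)$. Put $u=|h-y|/2$ and $h'=y-(h-y)/2$. Consider the hexagon with successive vertices
$$(x',h),\ (x'',h),\ (x''+u,y),\ (x'',h'),\ (x',h'),\ (x'-u,y).$$
Give its sides the weights $1,1,2,2,2,1$, starting with $[q',q'']$. Give its two vertical diagonals weight $-2$, and its horizontal diagonal weight $-3$. This chain has zero boundary.

Adding $|c|a(1-a)/M$ times this chain cancels the second term of (12). The new negative contributions lie on segments that have weight at least $w_0$, by $(*)$ for the $i$-th and $j$-th sequences. The number of moves and their coefficients are bounded independently of $Q$. Choose $M$ so large that all these contributions together are less than $w_0$, and then choose $Q$ close enough to the identity.

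The final chain is nonzero and nonnegative. It has moderately many segments and has zero boundary in $T_Q$. This proves Theorem D(2). ∎
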